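\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setenumerate{label={\rm(\alph*)}}
\newcommand{\R}{\mathbb R}
\newcommand{\Cx}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\BB}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\lebe}{\mathrm L}
\newcommand{\sobo}{\mathrm W}
\newcommand{\hold}{\mathrm C}
\newcommand{\besov}{\mathrm B}
\newcommand{\X}{\mathrm X}
\newcommand{\Tk}{\mathrm T_k}
\newcommand{\imag}{\mathrm i}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\lin}{Lin}
\DeclareMathOperator{\spt}{spt}
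\DeclareMathOperator{\curl}{curl}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Boundary cancellation]{Boundary cancellation and limiting $\lebe^1$-estimates\\ for elliptic boundary value problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the $k$th order operators $\A$ and the boundary operators $\BB$ of order less than $k$ for which
$$
\|D^{k-1}u\|_{\lebe^{\frac n{n-1}}(H^+)}\le c\bigl(\|\A u\|_{\lebe^1(H^+)}+\|\BB u\|_{\Tk(\partial H^+)}\bigr)
$$
holds on a halfspace $H^+\subset\R^n$, where $\Tk$ is the trace space of $\dot\sobo{}^{k,1}$. Besides ellipticity, cancellation and the Lopatinski\u{\i}--Shapiro condition, exactly one further condition is needed, a cancellation condition on the boundary. The same characterization holds for variable coefficients on bounded smooth domains, and for the optimal Lorentz and Besov targets.
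\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge2$ and $k\ge1$. We write $x=(x',t)\in\R^{n-1}\times\R$, $H=\{t=0\}\simeq\R^{n-1}$, $H^+=\{t>0\}$ and $\nu=e_n$. A boundary value problem on $H^+$ consists of operators
\begin{equation}\label{eq:AB}
\A u=\sum_{|\alpha|=k}A_\alpha\partial^\alpha u,\qquad
\BB_ju=\sum_{|\alpha|=j}B_{j,\alpha}\partial^\alpha u\big|_H\quad(0\le j\le k-1),
\end{equation}
with $A_\alpha\in\lin(V,W)$ and $B_{j,\alpha}\in\lin(V,E_j)$. Here $V,W,E_j$ are finite dimensional complex inner product spaces, and any $E_j$ may be trivial. Real systems are included by complexification. We put $\BB=(\BB_0,\dots,\BB_{k-1})$ and $E=E_0\oplus\dots\oplus E_{k-1}$, and denote symbols by $\A(\zeta)=\sum A_\alpha\zeta^\alpha$ and $\BB_j(\zeta)=\sum B_{j,\alpha}\zeta^\alpha$.

For $1<p<\infty$, two conditions govern the $\lebe^p$-estimates for such a problem \cite{ADN,Hormander}. First, $\A$ has to be \emph{elliptic}, meaning that $\A(\zeta)$ is injective for $\zeta\in\R^n\setminus\{0\}$. To state the second, let $\xi\in\R^{n-1}\setminus\{0\}$, let $\mathcal N(\xi)$ be the space of exponentially decaying solutions $w\colon[0,\infty)\to V$ of $\A(\imag\xi,\partial_t)w=0$, and put $\BB_\xi w=(\BB_j(\imag\xi,\partial_t)w(0))_j\in E$. The \emph{Lopatinski\u{\i}--Shapiro condition} reads
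\begin{equation}\tag{LS}\label{LS}
\BB_\xi\text{ is injective on }\mathcal N(\xi)\text{ for every }\xi\in\R^{n-1}\setminus\{0\}.
\end{equation}

At $p=1$ a further obstruction appears even without boundary. Following work of Bourgain and Brezis \cite{BB}, Van Schaftingen \cite[Thm.~1.3]{VS} proved that
\begin{equation}\label{eq:VS}
\|D^{k-1}u\|_{\lebe^{\frac n{n-1}}(\R^n)}\le c\|\A u\|_{\lebe^1(\R^n)}\quad\text{for all }u\in\hold_c^\infty(\R^n,V)
\end{equation}
if and only if $\A$ is elliptic and \emph{canceling}, that is, $\bigcap_{\zeta\in\R^n\setminus\{0\}}\im\A(\zeta)=\{0\}$. The optimal Lorentz and Besov targets were obtained by Stolyarov \cite{St}, the Lorentz estimate for div-curl systems being due to Hern\'andez and Spector \cite{HS}. For interior estimates with variable coefficients see Hounie and Picon \cite{HP}, and for Hodge systems on closed manifolds see Goodman, Hern\'andez and Spector \cite{GHS}.

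Van Schaftingen asked under which boundary conditions \eqref{eq:VS} persists on a halfspace \cite[Open Problem~3.3]{VSsurvey}. Particular problems, namely Dirichlet and Neumann problems and div-curl and Hodge systems, had been treated by Brezis and Van Schaftingen \cite{BrVS}. For general $\A$, the characterizations known to us concern the case $E=\{0\}$, in which no boundary condition is imposed. This case was settled on balls by Gmeineder and Rai\c t\u a \cite{GR}, and on halfspaces by Gmeineder, Rai\c t\u a and Van Schaftingen \cite[Thm.~1.1]{GRVS}: the estimate on $H^+$ holds precisely if $\A$ is elliptic and \emph{boundary elliptic}, i.e., $\A(\zeta+\imag\nu)$ is injective for all $\zeta\in\R^n$. General boundary value problems are left open in \cite{GRVS}.

In this paper we solve the general problem. As in \cite{GRVS}, boundary data $g=(g_0,\dots,g_{k-1})$ are measured in the trace norm of $\dot\sobo{}^{k,1}(H^+)$,
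$$
\|g\|_{\Tk(H)}=\|g_{k-1}\|_{\lebe^1(H)}+\sum_{j=0}^{k-2}\|g_j\|_{\dot\besov{}^{k-1-j}_{1,1}(H)} .
$$
We call $(\A,\BB)$ \emph{boundary canceling} if
\begin{equation}\tag{BC}\label{BC}
E_{k-1}\cap\mathcal I=\{0\},\qquad\text{where }\ \mathcal I:=\bigcap_{\xi\in\R^{n-1}\setminus\{0\}}\BB_\xi\,\mathcal N(\xi)\subset E.
\end{equation}
Informally, no solution of $\A u=0$ in $H^+$ has boundary data $(0,\dots,0,e\delta_0)$ with $e\ne0$.

\begin{theorem}\label{thm:main}
For $\A$ and $\BB$ as in \eqref{eq:AB}, the following are equivalent:
\begin{enumerate}
\item $\A$ is elliptic and canceling, and \eqref{LS} and \eqref{BC} hold.
\item There is $c>0$ such that, for all $u\in\hold_c^\infty(\R^n,V)$,
\begin{equation}\label{eq:main}
\|D^{k-1}u\|_{\lebe^{\frac n{n-1}}(H^+)}\le c\bigl(\|\A u\|_{\lebe^1(H^+)}+\|\BB u\|_{\Tk(H)}\bigr).
\end{equation}
\item For every $0<s<1$ and $p=\frac n{n-1+s}$, estimate \eqref{eq:main} holds with the left-hand side
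\begin{equation}\label{eq:strong}
\|D^{k-1}u\|_{\lebe^{\frac n{n-1},1}(H^+)}+\|\one_{H^+}D^{k-1}u\|_{\dot\besov{}^s_{p,1}(\R^n)} .
\end{equation}
\end{enumerate}
\end{theorem}

The main theorem of \cite{GRVS} corresponds to $E=\{0\}$, see Example~\ref{ex:none}. Condition \eqref{BC} does not follow from the other three, see Example~\ref{ex:lap}.

For maps that satisfy $\BB u=0$ exactly, the sharp condition is slightly weaker. Let $\tr_kw=(w,\partial_tw,\dots,\partial_t^{k-1}w)|_{t=0}$, and define the polynomial matrix $\mathbf B(\xi)\colon V^k\to E$ by $\BB_\xi w=\mathbf B(\xi)\tr_kw$ for all smooth $w$. We say that $\BB$ has \emph{constant rank} if the rank of $\mathbf B(\xi)$ is the same for all $\xi\neq0$. This is automatic if $k=1$, if $n=2$, or if $\BB$ is \emph{normal}, i.e., every $\BB_j(\nu)$ is surjective. The next result answers Van Schaftingen's question for all these boundary conditions, and also for all those satisfying \eqref{LS}, the class singled out in \cite{VSsurvey}.

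\begin{theorem}\label{thm:hom}
Let $\A$ and $\BB$ be as in \eqref{eq:AB}. Suppose that $\BB$ has constant rank or that \eqref{LS} holds. The following are equivalent:
\begin{enumerate}
\item $\A$ is elliptic and canceling, \eqref{LS} holds, and $\im\BB_{k-1}(\nu)\cap\mathcal I=\{0\}$.
\item There is $c>0$ such that, for all $u\in\hold_c^\infty(\R^n,V)$ with $\BB u=0$,
\begin{equation}\label{eq:hom}
\|D^{k-1}u\|_{\lebe^{\frac n{n-1}}(H^+)}\le c\|\A u\|_{\lebe^1(H^+)}.
\end{equation}
\end{enumerate}
In this case \eqref{eq:hom} also holds with the left-hand side \eqref{eq:strong}.
\end{theorem}

Since $\|\A u\|_{\lebe^1}$ does not in general control $\|D^ku\|_{\lebe^1}$, the usual perturbation argument does not carry halfspace estimates over to curved boundaries or variable coefficients. Our proof applies to them directly. Let $\Omega\subset\R^n$ be a bounded smooth domain with inner normal $\nu(x)$. Let $\A$ and $\BB_j$ have orders at most $k$ and $j$, with smooth coefficients on $\overline\Omega$ and $\partial\Omega$. Denote by $\A^x$ and $\BB^x_j$ their parts of order $k$ and $j$, frozen at $x$, and define $\Tk(\partial\Omega)$ with inhomogeneous Besov norms.

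\begin{theorem}\label{thm:domain}
In this setting, the following are equivalent:
\begin{enumerate}
\item $\A^x$ is elliptic and canceling for all $x\in\overline\Omega$, and for all $x\in\partial\Omega$ the pair $(\A^x,\BB^x)$ satisfies \eqref{LS} and \eqref{BC} on the halfspace with inner normal $\nu(x)$.
\item There is $c>0$ such that, for all $u\in\hold^\infty(\overline\Omega,V)$,
\begin{equation}\label{eq:domain}
\|D^{k-1}u\|_{\lebe^{\frac n{n-1}}(\Omega)}\le c\bigl(\|\A u\|_{\lebe^1(\Omega)}+\|\BB u\|_{\Tk(\partial\Omega)}+\|u\|_{\lebe^1(\Omega)}\bigr).
\end{equation}
\item For every $0<s<1$ and $p=\frac n{n-1+s}$, estimate \eqref{eq:domain} holds with the left-hand side $\|D^{k-1}u\|_{\lebe^{n/(n-1),1}(\Omega)}+\|u\|_{\besov^{k-1+s}_{p,1}(\Omega)}$.
\end{enumerate}
If every $\BB^x$ is normal, they are also equivalent to:
\begin{enumerate}[resume]
\item Estimate \eqref{eq:domain} holds for all $u\in\hold^\infty(\overline\Omega,V)$ with $\BB u=0$.
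\end{enumerate}
\end{theorem}

The proof in \cite{GRVS} bounds $\tr_ku$ in $\Tk(H)$ and then extends $u$ to $\R^n$. We use no such trace bound. Instead, we sweep a part of $\A u$ to the boundary and combine the interior and boundary data into a single measure $\mu$. The hypotheses provide, at every point and scale, a matrix-valued test function that equals the identity at that point and almost annihilates $\mu$. Proposition~\ref{prop:key} shows that this property alone bounds $\mu$ in a critical Besov space, in which elliptic estimates are available. That proposition is a variant of Stolyarov's theorem \cite{St,St2} which needs no translation or dilation invariance and tolerates errors. Its proof borrows from \cite{ASW,St} the idea of paying for sign changes with the telescoping increments of the $\lebe^1$-norms of mollifications. The monotonicity formula and the compactness and combinatorial arguments of \cite{St} are replaced by an average over scales.

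Section~\ref{sec:prel} collects facts on Besov norms and constructs solutions of adjoint systems. Section~\ref{sec:key} contains the estimate for measures, which is applied to boundary value problems in Section~\ref{sec:local}. The three theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:ex} gives examples.

\section{Besov norms and solutions of adjoint systems}\label{sec:prel}

We fix $0<s<1$ and $p=\frac n{n-1+s}$, so that $n/p'=1-s$, and put $q=\frac n{n-1}$. For an injective matrix $J$ we write $J^\dagger=(J^*J)^{-1}J^*$. In any dimension, $\chi\in\hold_c^\infty(B_1,[0,1])$ is a function equal to $1$ on $B_{1/2}$; in the variable $t$ we call it $\theta$. We set $\psi_0=\chi(\cdot/4)$ and fix a smooth $\psi\ge0$, compactly supported away from $0$ and positive on $\{\frac12\le|\xi|\le2\}$.

\subsection{Besov norms}
We use the standard trace, embedding and localization properties of Besov spaces from \cite{Triebel}, as well as Peetre's embedding $\besov^s_{p,1}(\R^n)\hookrightarrow\lebe^{q,1}(\R^n)$ \cite{Peetre}. If $T=\sum_{j\ge0}\Delta_jT$ is the Littlewood--Paley decomposition on $\R^m$ and $\sigma\in\R$, then
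\begin{equation}\label{eq:LP}
\|T\|_{\besov^\sigma_{p,1}}=\sum_{j\ge0}2^{j\sigma}\|\Delta_jT\|_p\simeq\|\psi_0(D)T\|_p+\int_0^1r^{-\sigma}\|\psi(rD)T\|_p\frac{\dif r}r .
\end{equation}
The space with the scaling of measures is
$$
\X(\R^m):=\besov^{-m/p'}_{p,1}(\R^m).
$$
Both $\lebe^p$ and $\besov^0_{1,1}$ embed into it. For a function $a_r(z)$ of $z\in\R^m$ and $0<r\le1$ we put
$$
[a]_m:=\int_0^1r^{-m/p}\|a_r\|_{\lebe^p(\R^m)}\frac{\dif r}r .
$$
For a matrix-valued $K$ and a vector-valued $T$, we write $K^{z,r}(x)=K(\frac{x-z}r)$ and $\langle T,K\rangle=\int KT$. For a Fourier multiplier $Y$ we then have
\begin{equation}\label{eq:kappa}
r^mY(rD)T(z)=\langle T,\kappa_Y^{z,r}\rangle,\qquad\kappa_Y(x):=(2\pi)^{-m}\int e^{-\imag x\cdot\xi}Y(\xi)\dif\xi .
\end{equation}
Finally, let $\phi(x)=(1+|x|^2)^{-\frac{m+1}2}$ and $\phi_r=\phi(\cdot/r)=c_0r^mP_r$, where $P_r$ is the Poisson kernel. Then
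\begin{equation}\label{eq:harnack}
\phi_\rho\le\phi_r\ \text{ for }\rho\le r,\qquad\phi_r(x+y)\simeq\phi_r(x)\ \text{ for }|y|\le\sqrt m\,r.
\end{equation}
For a finite measure $\mu$, Mikhlin's theorem gives $\|P_r*\Delta_j\mu\|_p\lesssim(1+2^jr)^{-m}\|\Delta_j\mu\|_p$, and $\|\Delta_j\mu\|_p\lesssim\|P_r*\mu\|_p$ if $r\le2^{-j}$. Hence
\begin{equation}\label{eq:poisson}
\|\mu\|_{\X(\R^m)}\simeq\int_0^1r^{m/p'}\|P_r*\mu\|_p\frac{\dif r}r .
\end{equation}

\begin{lemma}\label{lem:max}
Let $\mathcal K$ be a bounded set of matrix-valued Schwartz functions on $\R^m$, and put $\mathscr M_r\mu(z)=\sup_{K\in\mathcal K}|\langle\mu,K^{z,r}\rangle|$. For finite measures $\mu$ and $0<\delta\le1$,
$$
[\mathscr M_r\mu]_m\lesssim\|\mu\|_{\X(\R^m)},\qquad[\mathscr M_r(\mu-P_{\delta r}*\mu)]_m\lesssim\delta\|\mu\|_{\X(\R^m)} .
$$
\end{lemma}

\begin{proof}
If $j\ge1$, only the frequencies of $K$ of size comparable to $2^jr$ contribute to $\langle\Delta_j\mu,K^{z,r}\rangle$. When $2^jr\ge1$, the corresponding smooth frequency piece of $K$ is bounded by $c(2^jr)^{-m-2}\phi$. Using $|K|\lesssim\phi$ in the remaining cases, we obtain $\mathscr M_r\mu\lesssim\sum_j(1+2^jr)^{-m-2}\phi_r*|\Delta_j\mu|$, and so
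$$
r^{-m/p}\|\mathscr M_r\mu\|_p\lesssim r^{m/p'}\sum_{j\ge0}(1+2^jr)^{-m-2}\|\Delta_j\mu\|_p .
$$
Integration against $\dif r/r$ gives the first claim. For the second, apply the last display to $\mu-P_{\delta r}*\mu$ and use $\|\Delta_j(\mu-P_{\delta r}*\mu)\|_p\lesssim\delta2^jr\|\Delta_j\mu\|_p$ before integrating.
\end{proof}

\subsection{Solutions of adjoint systems}
Let $\cA=\sum_{i=1}^n\cA_i\partial_i$ be an elliptic first order operator from $\cV$ to $\cW$ with constant coefficients. As in \cite[Sec.~4]{VS}, let $N=2\dim\cV$ and define, for $\zeta\in\R^n$,
$$
\mathcal L(\zeta)=\sum_{|\beta|=N}\mathcal L_\beta\zeta^\beta:=\det\bigl(\cA(\zeta)^*\cA(\zeta)\bigr)\Id-\cA(\zeta)\operatorname{adj}\bigl(\cA(\zeta)^*\cA(\zeta)\bigr)\cA(\zeta)^* .
$$
Then $\ker\mathcal L(\zeta)=\im\cA(\zeta)$ for $\zeta\ne0$, and therefore
\begin{equation}\label{eq:kerL}
\bigcap_{|\beta|=N}\ker\mathcal L_\beta=\bigcap_{\zeta\ne0}\im\cA(\zeta).
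\end{equation}
Applying $\mathcal L$ to truncated monomials is a device of Bousquet and Van Schaftingen \cite{BoVS}.

\begin{lemma}\label{lem:L}
For $|\beta|=N$ and $\eta>0$, let $K_{\beta,\eta}=\sum_{|\alpha|=N}\mathcal L_\alpha\partial^\alpha\bigl(\chi(x/\eta)x^\beta/\beta!\bigr)$. Then $\spt K_{\beta,\eta}\subset B_\eta$, $K_{\beta,\eta}(0)=\mathcal L_\beta$ and $\sum_i\partial_iK_{\beta,\eta}\cA_i=0$. If $\beta=Ne_n$, then $K_{\beta,\eta}\cA_n=0$ on $H$.
\end{lemma}

\begin{proof}
The differential equation follows from $\mathcal L(\zeta)\cA(\zeta)=0$. On $H$ we have $K_{Ne_n,\eta}=\chi(\cdot/\eta)\mathcal L(\nu)$, and $\mathcal L(\nu)\cA_n=0$. The rest is immediate.
\end{proof}

For $\xi\in\R^{n-1}\setminus\{0\}$ put $\cA'_\xi=\imag\sum_{i<n}\xi_i\cA_i$ and $\cA_\xi=\cA_n\partial_t+\cA'_\xi$, and let
$$
\mathcal C(\xi)=\{w(0)\colon\cA_\xi w=0,\ w\text{ decays exponentially as }t\to\infty\}\subset\cV .
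$$
By scaling, $\mathcal C(\tau\xi)=\mathcal C(\xi)$ for $\tau>0$. The dimension of $\mathcal C(\xi)$ may jump, so there need not be a smooth Calder\'on projector onto it. The following substitute is enough.

\begin{lemma}\label{lem:ode}
There are matrices $\Psi(\xi,t)\colon\cV\to\cV$, $\Gamma(\xi,t)\colon\cW\to\cV$ and $Q(\xi)\colon\cV\to\cV$, smooth in $\xi\ne0$, in $t\in\R$ and in the coefficients of $\cA$, such that
$$
\partial_t\Gamma\,\cA_n=\Gamma\cA_\xi',\qquad\Gamma(\xi,0)\cA_n=-Q(\xi),\qquad\ker Q(\xi)=\mathcal C(\xi),
$$
and $w(t)=\Psi(\xi,t)w(0)$ for every decaying solution of $\cA_\xi w=0$. All derivatives of $\Psi$ and $\Gamma$ decay exponentially as $t\to\infty$, locally uniformly in the other variables.
\end{lemma}

\begin{proof}
Let $\cA_\xi^*=-\cA_n^*\partial_t+(\cA_\xi')^*$. By ellipticity, the square system $\cA_\xi^*\cA_\xi w=0$ has an invertible leading coefficient and no purely imaginary characteristic root. Its solution space, of dimension $2\dim\cV$, is thus the direct sum of the solutions decaying at $+\infty$ and those decaying at $-\infty$.

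The map $w\mapsto w(0)$ is injective on each summand. Indeed, if $w(0)=0$, integration by parts gives $\cA_\xi w=0$ on the relevant halfline, so $\partial_tw=-\cA_n^\dagger\cA_\xi'w$ there and $w=0$. By counting dimensions, the map is bijective on each summand. Let $\Psi(\xi,\cdot)v$ be the solution that decays at $+\infty$ and equals $v$ at $0$. Smoothness and decay follow by writing the stable part of the flow as a Cauchy integral over a locally fixed contour in the open left halfplane.

Put $\Gamma=(\cA_\xi\Psi)^*$ and $Q=-\Gamma(\xi,0)\cA_n$. The adjoint of the identity $\cA_\xi^*\Gamma^*=0$ is the asserted differential equation. It yields $\Gamma\cA_\xi w=\partial_t(\Gamma\cA_nw)$, so that $Qw(0)=\int_0^\infty\Gamma\cA_\xi w\dif t$ for smooth decaying $w$. Hence $\mathcal C(\xi)\subset\ker Q$. For $w=\Psi v$ we find that the inner product of $Qv$ with $v$ is $\int_0^\infty|\cA_\xi\Psi v|^2\dif t$, which gives the converse inclusion.
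\end{proof}

\section{An estimate for measures that do not concentrate}\label{sec:key}

The Dirac mass does not belong to $\X(\R^n)$. The next result says that a quantitative exclusion of Dirac masses suffices for a bound in this space. We write $\|\mu\|$ for the total variation.

\begin{proposition}\label{prop:key}
Let $G$ be a finite dimensional inner product space, and let $\mathcal K$ be a bounded set of Schwartz functions $K\colon\R^n\to\lin(G,G)$ with $K(0)=\Id$. Let $\mu\in\X(\R^n)$ be a finite $G$-valued measure, and let $a$ be measurable. Suppose that for all $z\in\R^n$ and $0<r\le1$ there is $K\in\mathcal K$ with $|\langle\mu,K^{z,r}\rangle|\le a_r(z)$. Then
$$
\|\mu\|_{\X(\R^n)}\le c(n,p,\mathcal K)\bigl(\|\mu\|+[a]_n\bigr).
$$
\end{proposition}

\begin{proof}
Put
$$
S(r)=\|P_r*\mu\|_1,\qquad\Theta(r)=r^{n/p'}\|P_r*\mu\|_p,\qquad I=\int_0^1\Theta(r)\frac{\dif r}r .
$$
Then $S$ is nonincreasing, $S\le\|\mu\|$ and $\Theta\lesssim\|\mu\|$. By \eqref{eq:poisson}, $I\simeq\|\mu\|_\X<\infty$. Let $M\in\mathbb N$, $\varepsilon=2^{-M}$ and $0<\delta\le\varepsilon$ be parameters. Below, $c$ and the implicit constants are independent of $M$ and $\delta$, and $c_M$ is independent of $\delta$. Fix $0<r<1$ and set
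$$
v=P_{\delta r}*\mu,\qquad m_\rho=\phi_\rho*|v|,\qquad d=m_r-|\phi_r*v| .
$$

\emph{Step 1: The defect $d$.} We have
$$
d(z)=\min_{e\in G,\,|e|=1}\phi_r*\bigl(|v|-\operatorname{Re}(v,e)_G\bigr)(z),
$$
and the functions in brackets are nonnegative. Thus \eqref{eq:harnack} has two consequences. The first is
\begin{equation}\label{eq:d1}
m_\rho\le|\phi_\rho*v|+d\qquad\text{for }0<\rho\le r.
\end{equation}
The second is that $d$, like $m_r$, varies by at most a constant factor on each cube of side $r$. In particular $\|d\|_\infty\lesssim r^{-n}\|d\|_1$. As $\|d\|_1=c_0r^n(S(\delta r)-S(r+\delta r))$, we get
\begin{equation}\label{eq:d2}
r^{-n/p}\|d\|_p\lesssim S(\delta r)-S(2r),\qquad r^{-n/p}\|m_r\|_p\lesssim\Theta(r)+S(\delta r)-S(2r).
\end{equation}

\emph{Step 2: Averaging over scales.} Fix $z$. For $1\le l\le M$ let $\rho_l=2^{-l}r$, and let $K_l\in\mathcal K$ be given by the hypothesis at $(z,\rho_l)$. Since $\phi(0)\Id=K_l(0)$, we have $|\phi(y)\Id-K_l(y)|\lesssim\min\{|y|,|y|^{-n-1}\}$. Hence
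$$
\sum_{l=1}^M|\phi(2^ly)\Id-K_l(2^ly)|\lesssim\phi(y)
$$
uniformly in $M$. It follows that $\sum_l|\phi_{\rho_l}*v(z)|\le c\,m_r(z)+\tilde a_r(z)$, where
$$
\tilde a_r=\sum_{l=1}^M\bigl(a_{\rho_l}+\mathscr M_{\rho_l}(\mu-P_{\delta r}*\mu)\bigr).
$$
Lemma~\ref{lem:max} gives $[\tilde a]_n\le c_M([a]_n+\delta I)$. Since $m_{\varepsilon r}\le m_{\rho_l}$ for each $l$, averaging \eqref{eq:d1} over $\rho=\rho_1,\dots,\rho_M$ yields
\begin{equation}\label{eq:gain}
m_{\varepsilon r}\le\frac cMm_r+d+\tilde a_r .
\end{equation}

\emph{Step 3: Integration in $z$.} Distinguishing whether or not the first term on the right of \eqref{eq:gain} exceeds the sum of the others, we find
\begin{equation}\label{eq:gainp}
m_{\varepsilon r}^p\le\Bigl(\frac{2c}M\Bigr)^{p-1}m_r^{p-1}m_{\varepsilon r}+2^p(d+\tilde a_r)^p .
\end{equation}
The semigroup property gives $\phi_r*\phi_{\varepsilon r}\lesssim(\varepsilon r)^n\phi_r$. On a cube $C$ of side $r$ we thus have $\int_Cm_{\varepsilon r}\lesssim\inf_C\phi_r*m_{\varepsilon r}\lesssim(\varepsilon r)^n\inf_Cm_r$. Summing over a grid of such cubes shows that $\int m_r^{p-1}m_{\varepsilon r}\lesssim\varepsilon^n\int m_r^p$. Therefore \eqref{eq:gainp} implies
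$$
(\varepsilon r)^{-n/p}\|m_{\varepsilon r}\|_p\le cM^{-1/p'}r^{-n/p}\|m_r\|_p+c_Mr^{-n/p}\|d+\tilde a_r\|_p .
$$
The left-hand side is at least $c_0(\varepsilon r)^{n/p'}\|P_{\varepsilon r+\delta r}*\mu\|_p\gtrsim\Theta(2\varepsilon r)$, because $\delta\le\varepsilon$. With \eqref{eq:d2},
$$
\Theta(2\varepsilon r)\le cM^{-1/p'}\Theta(r)+c_M\bigl(S(\delta r)-S(2r)+r^{-n/p}\|\tilde a_r\|_p\bigr).
$$

\emph{Step 4: Integration in $r$.} Telescoping gives $\int_0^1(S(\delta r)-S(2r))\frac{\dif r}r\le\log(2/\delta)\|\mu\|$. Moreover $\int_{2\varepsilon}^1\Theta\frac{\dif r}r\lesssim M\|\mu\|$. Hence
$$
I\le\bigl(cM^{-1/p'}+c_M\delta\bigr)I+c_M\bigl(\log(2/\delta)\|\mu\|+[a]_n\bigr).
$$
Choose $M$ large, then $\delta$ small, and absorb the first term.
\end{proof}

\section{Local estimates up to the boundary}\label{sec:local}

\subsection{First order systems}
Let $\cA=\sum_i\cA_i(x)\partial_i$ act from $\cV$ to $\cW$, and let $\cB(x')\in\lin(\cV,\cE)$ and $L(x)\in\lin(\cW,\cV)$. All these matrices are smooth near the origin. We are also given subspaces $\cV_0\subset\cV$, $\cW_0\subset\cW$ and $Z\subset\cE$ such that
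\begin{equation}\label{eq:structure}
L(x)\cA_n(x)=\Id,\qquad L(x)\cW_0\subset\cV_0,\qquad\cB(x')\cV_0\subset Z .
\end{equation}
Let $\pi$ be the orthogonal projection onto $Z^\perp$, and let $\cA^z$ be $\cA$ frozen at $z$. With $\mathcal C(\xi)$ formed from $\cA^0$, consider the conditions
\begin{enumerate}[label={\rm(\roman*)}]
\item $\cA^0$ is elliptic;
\item $\cW_0\cap\bigcap_{\zeta\ne0}\im\cA^0(\zeta)=\{0\}$;
\item $\cB(0)$ is injective on $\mathcal C(\xi)$ for all $\xi\ne0$;
\item $Z\cap\bigcap_{\xi\ne0}\cB(0)\mathcal C(\xi)=\{0\}$.
\end{enumerate}

\begin{proposition}\label{prop:first}
Assume {\rm(i)--(iv)}. There are $R,c>0$ with the following property. If $U\in\hold_c^\infty(B_R,\cV)$, if $f:=\cA U$ takes values in $\cW_0$, and if $g:=\cB U|_H$, then
\begin{equation}\label{eq:first}
\|\one_{H^+}U\|_{\besov^s_{p,1}(\R^n)}\le c\bigl(\|f\|_{\lebe^1(H^+)}+\|g\|_{\lebe^1(H)}+\|\pi g\|_{\X(H)}+\|U\|_{\lebe^p(H^+)}\bigr).
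\end{equation}
Under {\rm(i)} and {\rm(ii)} alone, the same holds with $\R^n$ in place of $H^+$ and without the terms in $g$.
\end{proposition}

\begin{proof}
Compose all coefficients with $x\mapsto\chi(\frac x{2R})x$. They are then unchanged on $B_R$, are globally defined with bounded derivatives, satisfy \eqref{eq:structure}, and are uniformly close to their values at $0$ if $R$ is small. We use the smallness of $R$ only to keep uniformly injective certain matrices that are injective for the coefficients at $0$ and depend continuously on the frozen coefficients and on a compact set of frequencies.

Let $\Lambda$ be the bracket in \eqref{eq:first}. We call a function $a_r(z)$ of $z\in\R^n$, respectively of $z\in H$, \emph{controlled} if it is dominated by a function with $[\,\cdot\,]_n\lesssim\Lambda$, respectively $[\,\cdot\,]_{n-1}\lesssim\Lambda$. If $a$ is controlled on $H$, then $\one_{\{|z_n|\le r\}}a_r(z')$ is controlled on $\R^n$. All test functions below may depend on $z$ and on $r\in(0,1]$, but they stay in bounded subsets of the Schwartz space that do not depend on $U$.

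\emph{Step 1: The measure.} Fix $\varrho\in\hold_c^\infty(\R^{n-1})$ with integral one, and sweep $Lf$ to the boundary:
$$
F(x')=\int_0^\infty\!\!\int_{\R^{n-1}}\varrho(y')(Lf)(x'-ty',t)\dif y'\dif t .
$$
Then $F\in\hold_c^\infty(H,\cV_0)$ and $\|F\|_{\lebe^1(H)}\lesssim\|f\|_{\lebe^1(H^+)}$. With $\delta_H$ the surface measure of $H$, put
$$
U_+=\one_{H^+}U,\quad b=U|_H+F,\quad\lambda=\one_{H^+}f-\cA_nF\delta_H,\quad h=g+\cB F,\quad\mu=(\lambda,h\delta_H).
$$
Then $\mu$ takes values in $\cW\oplus\cE$, $\|\mu\|\lesssim\Lambda$, and
\begin{equation}\label{eq:system}
\cA U_+=\lambda+\cA_nb\,\delta_H,\qquad\cB b=h,\qquad\pi h=\pi g .
\end{equation}
Since $\mu$ consists of bounded densities on $H^+$ and on $H$, we have $\|P_r*\mu\|_\infty=O(1/r)$, and so $\|P_r*\mu\|_p=O(r^{-1/p'})$. As $n\ge2$, \eqref{eq:poisson} shows that $\mu\in\X(\R^n)$.

\emph{Step 2: Freezing the coefficients.} Let $\omega_r=\phi_r*(|U_+|+r|\lambda|)$. Young's inequality gives $r^{-n/p}\|\omega_r\|_p\lesssim(r^{n/p'}+r)\Lambda$. By \eqref{eq:harnack}, $r^{-(n-1)/p}\|\omega_r\|_{\lebe^p(H)}$ obeys the same bound. So $\omega$ is controlled on $\R^n$ and on $H$. Integration by parts and the identity $b\,\delta_H=L\cA U_+-L\lambda$ show that, for test functions $K$,
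\begin{equation}\label{eq:crude}
r|\langle\partial_iU_+,K^{z,r}\rangle|+r|\langle b\,\delta_H,K^{z,r}\rangle|\lesssim\omega_r(z).
\end{equation}
The functions $y\mapsto r^{-1}K(y)(\cA_i(z+ry)-\cA_i(z))$ again form a bounded set of test functions, and the same is true with $\cB$ in place of $\cA_i$. Thus \eqref{eq:system} and \eqref{eq:crude} give
\begin{align}
|\langle\cA^zU_+-\cA_n(z)b\,\delta_H-\lambda,K^{z,r}\rangle|&\lesssim\omega_r(z),\label{eq:frozenA}\\
|\langle(\cB(z')b-h)\delta_H,K^{z,r}\rangle|&\lesssim\omega_r(z).\label{eq:frozenB}
\end{align}

\emph{Step 3: A Green formula.} Let $z\in H$, and form $\Gamma$ and $Q$ from $\cA^z$ by Lemma~\ref{lem:ode}. Define $J(\xi)\colon\cV\to\cV\oplus\cE$ by $J(\xi)v=(Q(\xi)v,\cB(z')v)$. By (iii), it is injective for $\xi$ near $\spt\psi$, uniformly in $z$, if $R$ is small. For a smooth matrix $Y=(Y_1,Y_2)$ acting on $\cV\oplus\cE$ and supported in $\spt\psi\subset\R^{n-1}$, put
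$$
\Phi(x',t)=(2\pi)^{1-n}\!\int e^{-\imag x'\cdot\xi}\,Y_1(\xi)\Gamma(\xi,t)\dif\xi,\qquad K_Y(x)(w,e)=\Phi(x)w+\theta(t)\kappa_{Y_2}(x')e .
$$
For $t<0$ we multiply $\Phi$ by $\theta(t)$, which makes it a Schwartz function. By Lemma~\ref{lem:ode}, $\sum_i\partial_i\Phi\,\cA_i(z)=0$ in $H^+$, so $\langle\cA^zU_+,\Phi^{z,r}\rangle=0$. Also $\Phi\cA_n(z)=-\kappa_{Y_1Q}$ on $H$. Adding \eqref{eq:frozenA} and \eqref{eq:frozenB}, and using \eqref{eq:kappa}, we obtain
\begin{equation}\label{eq:green}
\bigl|r^{n-1}(YJ)(rD')b(z')-\langle\mu,K_Y^{z,r}\rangle\bigr|\lesssim\omega_r(z)\qquad\text{for }z\in H .
\end{equation}

\emph{Step 4: Test functions at the boundary.} For $z\in H$ we define four test functions $K_1,\dots,K_4$, acting on $(w,e)\in\cW\oplus\cE$, such that each $\langle\mu,K_i^{z,r}\rangle$ is controlled on $H$.

First, let $K_1(w,e)=K_{Ne_n,1}w$, formed from $\cA^z$. Lemma~\ref{lem:L} and \eqref{eq:frozenA} give $|\langle\mu,K_1^{z,r}\rangle|\lesssim\omega_r(z)$.

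Second, let $K_2(y)(w,e)=\chi(y)L(z+ry)w$. By $L\cA_n=\Id$ and the definition of $F$,
$$
\langle\mu,K_2^{z,r}\rangle=\int_{H^+}\vartheta^{z,r}Lf\dif x,\qquad\vartheta(x',t):=\chi(x',t)-\int\varrho(y')\chi(x'+ty',0)\dif y' .
$$
We have $\|\vartheta(\cdot,t)\|_{\lebe^p(\R^{n-1})}\lesssim\min\{t,t^{-(n-1)/p'}\}$, by the mean value theorem for $t\le1$ and by Young's inequality for $t\ge1$. Minkowski's inequality now gives
$$
\bigl[\langle\mu,K_2^{z,r}\rangle\bigr]_{n-1}\lesssim\int_{H^+}|f(x',t)|\int_0^\infty\min\Bigl\{\frac tr,\Bigl(\frac rt\Bigr)^{\frac{n-1}{p'}}\Bigr\}\frac{\dif r}r\dif x\lesssim\|f\|_{\lebe^1(H^+)} .
$$

Third, let $K_3(y)(w,e)=\chi(y)\pi e$. Here we use $\pi h=\pi g$ and Lemma~\ref{lem:max} on $H$.

Fourth, let $K_4=K_Y$ with $Y=\psi\Pi$, where $\Pi=\Id-JJ^\dagger$ is the orthogonal projection onto $(\im J)^\perp$. Then $YJ=0$, and \eqref{eq:green} applies.

Let $K=(K_1,K_2,K_3,K_4)$. The matrix $K(0)$ is a continuous function of the coefficients at $z$ and does not depend on $r$. We claim that it is injective for $z=0$. Let $K(0)(w,e)=0$. The first component gives $\mathcal L(\nu)w=0$, so $w\in\im\cA_n(0)$. The second gives $L(0)w=0$, and hence $w=0$. The third gives $e\in Z$. The fourth now reads $\int\psi(\xi)\Pi(\xi)(0,e)\dif\xi=0$. Taking the inner product with $(0,e)$, we see that $(0,e)\in\im J(\xi)$ whenever $|\xi|=1$. This means $e\in\cB(0)\ker Q(\xi)=\cB(0)\mathcal C(\xi)$, so $e=0$ by (iv).

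For small $R$, $K(0)$ is therefore uniformly injective. The functions $K$ are uniformly Lipschitz, so there is $\eta\in(0,1)$ such that $K(\tau\nu)$ is uniformly injective for $|\tau|\le\eta$.

\emph{Step 5: The bound for $\mu$.} We verify the hypothesis of Proposition~\ref{prop:key} with a controlled function $a$. Let $z\in\R^n$ and $\tau=z_n/r$.

If $|\tau|\le\eta$, take $K$ from Step~4 at $\bar z=(z',0)$ and put $\tilde K(y)=K(\tau\nu)^\dagger K(y+\tau\nu)$. Then $\tilde K(0)=\Id$ and $\tilde K^{z,r}=K(\tau\nu)^\dagger K^{\bar z,r}$. So $\langle\mu,\tilde K^{z,r}\rangle$ is controlled in this region.

If $|\tau|>\eta$, then $B_{\eta r}(z)$ does not meet $H$, and on this ball $\mu$ takes values in $\cW_0\oplus\{0\}$. Let $\pi_0$ be the orthogonal projection of $\cW\oplus\cE$ whose kernel is this subspace. With $K_{\beta,\eta}$ formed from $\cA^z$, put
$$
K(y)(w,e)=\bigl((K_{\beta,\eta}(y)w)_{|\beta|=N},\ \chi(y/\eta)\pi_0(w,e)\bigr).
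$$
Lemma~\ref{lem:L} and \eqref{eq:frozenA} give $|\langle\mu,K^{z,r}\rangle|\lesssim\omega_r(z)$. The matrix $K(0)$ does not depend on $\eta$. By \eqref{eq:kerL} and (ii) it is uniformly injective for small $R$, and we take $\tilde K=K(0)^\dagger K$.

Proposition~\ref{prop:key} now yields $\|\mu\|_{\X(\R^n)}\lesssim\Lambda$.

\emph{Step 6: The bounds for $b$ and $U$.} By Lemma~\ref{lem:max}, $\langle\mu,K^{z,r}\rangle$ is controlled on $\R^n$ for every bounded set of test functions. It is also controlled on $H$. To see this, enlarge the set by all translates by vectors of length at most one. Then $|\langle\mu,K^{z,r}\rangle|\le\mathscr M_r\mu(z+t\nu)$ for $|t|\le r$, and we average the $p$th power over $t$.

Take $Y=\psi J^\dagger$ in \eqref{eq:green}. It follows that $r^{n-1}\psi(rD')b$ is controlled on $H$. Also $|\psi_0(D')b|\lesssim\omega_1$ by \eqref{eq:crude}. So \eqref{eq:LP} gives $\|b\|_{\X(H)}\lesssim\Lambda$.

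For a bounded set of test functions $K$, the functions $(1+|\tau|)^2K(\cdot,\tau)$, $\tau\in\R$, form a bounded set of test functions on $H$. With $\mathscr M_r$ formed from the latter set, $|\langle b\,\delta_H,K^{z,r}\rangle|\le(1+|z_n|/r)^{-2}\mathscr M_rb(z')$. By Lemma~\ref{lem:max}, this is controlled on $\R^n$. In view of \eqref{eq:frozenA}, so is $\langle\cA^zU_+,K^{z,r}\rangle$. Choose $K=\kappa_Y$ on $\R^n$ with $Y(\zeta)=\psi(\zeta)\cA^z(\imag\zeta)^\dagger$. Then $\langle\cA^zU_+,K^{z,r}\rangle=r^{n-1}\psi(rD)U_+(z)$. Since $n-1-n/p=-s$, we have shown that
$$
\int_0^1r^{-s}\|\psi(rD)U_+\|_p\frac{\dif r}r\lesssim\Lambda .
$$
Together with $\|\psi_0(D)U_+\|_p\lesssim\Lambda$ and \eqref{eq:LP}, this is \eqref{eq:first}.

For the last assertion of the proposition, take $U_+=U$, $\lambda=f$, $b=0$ and $h=0$. Omit Steps~3 and~4, and use the second case of Step~5, with $\eta=1$, at every point.
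\end{proof}

\subsection{Operators of higher order}\label{sec:reduction}
Let now $\A$ and $\BB_j$ have smooth coefficients near $0$, possibly with lower order terms, and let $A_\alpha(x)$ and $B_{j,\alpha}(x')$ be the coefficients of their principal parts. We rewrite the problem as a first order system for $U=(\partial^\alpha u)_{|\alpha|=k-1}$.

Let $\cV$ be the space of families $(U_\alpha)_{|\alpha|=k-1}$ in $V$. For $\alpha\ne0$, let $i(\alpha)$ be the least $i$ with $\alpha_i>0$. Define
\begin{gather*}
\cA U=\Bigl(\sum_{|\alpha|=k}A_\alpha\partial_{i(\alpha)}U_{\alpha-e_{i(\alpha)}},\ \curl U\Bigr),\qquad
\curl U=\bigl(\partial_jU_{\beta+e_i}-\partial_iU_{\beta+e_j}\bigr)_{|\beta|=k-2,\ i<j},\\
(\cB U)_{j,\beta}=\sum_{|\alpha|=j}B_{j,\alpha}U_{\alpha+\beta}\qquad(0\le j\le k-1,\ |\beta|=k-1-j,\ \beta_n=0).
\end{gather*}
For $k=1$ the curl is absent. The component $(k-1,0)$ identifies $E_{k-1}$ with a subspace of the target $\cE$ of $\cB$. Put $\cW_0=W\oplus\{0\}$ and $\cV_0=\{U\colon U_\alpha=0\text{ for }\alpha\ne(k-1)e_n\}$.

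Suppose that $\A^0$ is elliptic. The $W$-component of $\cA_nU$ is $\A^x(\nu)U_{(k-1)e_n}$, and the curl component with index $(\beta,i,n)$ is $U_{\beta+e_i}$. A left inverse of $\cA_n$ is thus given by
$$
L(w,c)_{(k-1)e_n}=\A^x(\nu)^\dagger w,\qquad L(w,c)_\alpha=c_{\alpha-e_{i(\alpha)},\,i(\alpha),\,n}\quad\text{for }\alpha\ne(k-1)e_n .
$$
Clearly $L\cW_0\subset\cV_0$ and $\cB(x')\cV_0=\im\BB^{x'}_{k-1}(\nu)\subset E_{k-1}$.

Next we translate (i)--(iv). If $\zeta_l\ne0$ and the symbol of $\curl$ at $\zeta$ annihilates $U$, then $U_{\beta+e_j}=\zeta_j\zeta_l^{-1}U_{\beta+e_l}$. By iteration, $U=(\zeta^\alpha v)_\alpha$ for some $v\in V$, and then $\cA^0(\zeta)U=(\A^0(\zeta)v,0)$. Hence (i) holds, and (ii) holds if $\A^0$ is canceling. The same iteration shows that the decaying solutions of $\cA^0_\xi\mathbf w=0$ are exactly
\begin{equation}\label{eq:jets}
\mathbf w=\bigl((\imag\xi,\partial_t)^\alpha w\bigr)_{|\alpha|=k-1},\quad w\in\mathcal N(\xi);\qquad\text{here }w=(\imag\xi_l)^{1-k}\mathbf w_{(k-1)e_l}\text{ if }\xi_l\ne0.
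\end{equation}
For these, $(\cB(0)\mathbf w(0))_{j,\beta}=(\imag\xi)^\beta(\BB^0_\xi w)_j$. Thus, for $e\in E_{k-1}$,
\begin{equation}\label{eq:jetsB}
\cB(0)\mathbf w(0)=e\iff\BB^0_\xi w=e .
\end{equation}
So \eqref{LS} implies (iii), and $Z\cap\mathcal I=\{0\}$ implies (iv) for any subspace $Z\subset E_{k-1}$.

\begin{corollary}\label{cor:local}
Let $Z$ be a subspace with $\im\BB^{x'}_{k-1}(\nu)\subset Z\subset E_{k-1}$ for $x'$ near $0$. Suppose that $\A^0$ is elliptic and canceling, and that $(\A^0,\BB^0)$ satisfies \eqref{LS} and $Z\cap\mathcal I=\{0\}$. Then there are $R,c>0$ such that
$$
\|\one_{H^+}D^{k-1}u\|_{\besov^s_{p,1}(\R^n)}\le c\bigl(\|\A u\|_{\lebe^1(H^+)}+\|\BB u\|_{\Tk(H)}+\|u\|_{\sobo^{k-1,p}(H^+)}\bigr)
$$
for all $u\in\hold_c^\infty(B_R,V)$ for which $\BB_{k-1}u$ takes values in $Z$. If we only assume that $\A^0$ is elliptic and canceling, the same holds with $\R^n$ in place of $H^+$ and without $\BB$.
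\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:first} to $U=(\partial^\alpha u)_{|\alpha|=k-1}$. Then $f$ takes values in $\cW_0$, and it differs from $(\A u,0)$ by derivatives of $u$ of order at most $k-1$. Similarly, $g_{j,\beta}$ differs from $\partial^\beta\BB_ju$ by traces of derivatives of order at most $k-2$. These traces have support in $B_R$ and are bounded in $\lebe^p(H)$, hence in $\lebe^1(H)\cap\X(H)$, by $\|u\|_{\sobo^{k-1,p}(H^+)}$. For $j\le k-2$ we have
$$
\|\partial^\beta\BB_ju\|_{\lebe^1(H)}+\|\partial^\beta\BB_ju\|_{\X(H)}\lesssim\|\partial^\beta\BB_ju\|_{\besov^0_{1,1}(H)}\lesssim\|\BB_ju\|_{\dot\besov{}^{k-1-j}_{1,1}(H)} .
$$
Finally, $\pi\BB_{k-1}u=0$, so only the $\lebe^1$-norm of $\BB_{k-1}u$ enters.
\end{proof}

\section{Proofs of the Sobolev estimates}\label{sec:proofs}

We first prove that the conditions are necessary. In this section, $\hat u$ is the Fourier transform in $x'$. Let $\mathcal S_0$ be the space of Schwartz maps on $\overline{H^+}$ for which $\hat u(\xi,t)$ vanishes for $\xi$ outside a compact subset of $\R^{n-1}\setminus\{0\}$. Since $q\le2$ and $q'=n$, the Hausdorff--Young inequality gives
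\begin{equation}\label{eq:HY}
\|D^{k-1}u\|_{\lebe^q(H^+)}^q\gtrsim\int_0^\infty\|\widehat{D^{k-1}u}(\cdot,t)\|_{\lebe^n(\R^{n-1})}^q\dif t .
\end{equation}
We use the right inverse $\ext\gamma=\theta(t)\sum_{j<k}\gamma_jt^j/j!$ of $\tr_k$. As in \cite{Mironescu} and \cite[Sec.~2]{GRVS}, we also use the thin layers
\begin{equation}\label{eq:layer}
\ell_\varepsilon g(x',t)=\theta(t/\varepsilon)\frac{t^{k-1}}{(k-1)!}g(x').
\end{equation}
For a Schwartz map $g$ they satisfy $\tr_k\ell_\varepsilon g=(0,\dots,0,g)$, and $\|\ell_\varepsilon g\|_{\sobo^{k,1}(H^+)}\lesssim\|g\|_{\lebe^1(H)}$ once $\varepsilon$ is small in terms of $g$.

\begin{lemma}\label{lem:density}
If \eqref{eq:main} holds as stated, it holds for all $u\in\mathcal S_0$. If \eqref{eq:hom} holds as stated, it holds for all $u\in\mathcal S_0$ with $\BB u=0$.
\end{lemma}

\begin{proof}
All norms involved are continuous on the Schwartz space, so the first claim follows by cutting off. For the second, let $\mathbf G(\xi)$ be a polynomial matrix whose columns generate the module of polynomial solutions of $\mathbf B\gamma=0$. The ring of smooth germs at a point is flat over the ring of analytic germs \cite[Ch.~VI, Cor.~1.12]{Malgrange}, and hence over the polynomials. This means that every smooth solution of $\mathbf B\gamma=0$ is locally of the form $\mathbf G\sigma$ with $\sigma$ smooth.

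Let $u\in\mathcal S_0$ and $\BB u=0$. By a partition of unity in $\xi$, we get $\tr_ku=\mathbf G(D')\varphi$ for a Schwartz map $\varphi$. Write $u=\ext(\mathbf G(D')\varphi)+u_0$, so that $\tr_ku_0=0$. The maps $\ext\bigl(\mathbf G(D')(\chi(\cdot/l)\varphi)\bigr)+\chi(\cdot/l)u_0$ have compact support, are annihilated by $\BB$, and tend to $u$ in the Schwartz space as $l\to\infty$.
\end{proof}

\begin{lemma}\label{lem:LS}
Condition \eqref{LS} follows from \eqref{eq:main}. If $\BB$ has constant rank, it also follows from \eqref{eq:hom}.
\end{lemma}

\begin{proof}
Suppose that $0\ne w\in\mathcal N(\xi_0)$ and $\BB_{\xi_0}w=0$. In the first case put $w_\xi=w$. In the second, the orthogonal projection $\mathbf P(\xi)$ onto $\ker\mathbf B(\xi)$ is smooth, and we put $w_\xi=w+\ext((\mathbf P(\xi)-\Id)\tr_kw)$, so that $\BB_\xi w_\xi=0$. In both cases $w_{\xi_0}=w$. For small $\varepsilon$ define $u_\varepsilon\in\mathcal S_0$ by
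$$
\hat u_\varepsilon(\xi,t)=\chi\bigl((\xi-\xi_0)/\varepsilon\bigr)w_\xi(t).
$$
Both $\A(\imag\xi,\partial_t)w_\xi$ and $\BB_\xi w_\xi$ vanish at $\xi_0$. As functions of $(\xi-\xi_0)/\varepsilon$ and $t$, the transforms of $\A u_\varepsilon$ and $\BB u_\varepsilon$ are therefore $O(\varepsilon)$ in every Schwartz seminorm. An affine change of the frequency variable preserves the $\lebe^1$-norm of the inverse transform, and $\BB u_\varepsilon$ has spectrum in a fixed annulus. Hence $\|\A u_\varepsilon\|_{\lebe^1(H^+)}+\|\BB u_\varepsilon\|_{\Tk(H)}\lesssim\varepsilon$. But \eqref{eq:HY} gives $\|D^{k-1}u_\varepsilon\|_{\lebe^q(H^+)}\gtrsim\varepsilon^{(n-1)/n}$. This contradicts Lemma~\ref{lem:density} as $\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{lem:BC}
Let $\A$ be elliptic and let \eqref{LS} hold. Then \eqref{eq:main} implies \eqref{BC}, and \eqref{eq:hom} implies $\im\BB_{k-1}(\nu)\cap\mathcal I=\{0\}$.
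\end{lemma}

\begin{proof}
Let $0\ne e\in E_{k-1}\cap\mathcal I$. For each $\xi\ne0$ there is a unique $w_\xi\in\mathcal N(\xi)$ with $\BB_\xi w_\xi=e$. Let $\mathbf w_\xi$ be the corresponding solution \eqref{eq:jets} of the first order system, and let $J=(Q,\cB)$ as before. By \eqref{eq:jetsB} and Lemma~\ref{lem:ode},
$$
\mathbf w_\xi(t)=\Psi(\xi,t)J(\xi)^\dagger(0,e).
$$
So $\mathbf w_\xi$ and $w_\xi$ are smooth in $(\xi,t)$, and all their derivatives decay exponentially in $t$, locally uniformly in $\xi$. Uniqueness gives $\mathbf w_{\tau\xi}(t)=\mathbf w_\xi(\tau t)$ for $\tau>0$. Being a nontrivial solution of $\partial_t\mathbf w=-\cA_n^\dagger\cA'_\xi\mathbf w$, the map $\mathbf w_\xi$ has no zeros. Hence $|\mathbf w_\xi(t)|\gtrsim1$ for $0\le t\le1/|\xi|$.

For $M>8$ let $\hat g_M=\psi_0(\cdot/M)-\psi_0$, and define $u_M\in\mathcal S_0$ by $\hat u_M(\xi,t)=\hat g_M(\xi)w_\xi(t)$. Then
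$$
\A u_M=0,\qquad\BB u_M=(0,\dots,0,g_Me),\qquad\|g_M\|_{\lebe^1(H)}\lesssim1 .
$$
If $1/M\le t\le1/8$, then $\hat g_M=1$ on $\{\frac1{2t}\le|\xi|\le\frac1t\}$. As $q(n-1)/n=1$, \eqref{eq:HY} gives
$$
\|D^{k-1}u_M\|^q_{\lebe^q(H^+)}\gtrsim\int_{1/M}^{1/8}\frac{\dif t}t\longrightarrow\infty\qquad(M\to\infty).
$$
By Lemma~\ref{lem:density}, \eqref{eq:main} fails.

If moreover $e=\BB_{k-1}(\nu)v$, then $u_M-\ell_\varepsilon(g_Mv)\in\mathcal S_0$ is annihilated by $\BB$. For $\varepsilon=\varepsilon(M)$ small, the layers are bounded in $\sobo^{k,1}(H^+)\hookrightarrow\sobo^{k-1,q}(H^+)$. So \eqref{eq:hom} fails too.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:hom}]
Assume (b) in either theorem. Every compactly supported map can be translated into $H^+$, so \eqref{eq:VS} holds. By \cite[Thm.~1.3]{VS}, $\A$ is elliptic and canceling. The rest of (a) follows from Lemmas~\ref{lem:LS} and~\ref{lem:BC}.

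Assume (a). Put $Z=E_{k-1}$ for Theorem~\ref{thm:main} and $Z=\im\BB_{k-1}(\nu)$ for Theorem~\ref{thm:hom}. Given an admissible $u$, apply Corollary~\ref{cor:local} to
\begin{equation}\label{eq:scaling}
u_\varepsilon=\varepsilon^{k-n}u(\cdot/\varepsilon)
\end{equation}
for small $\varepsilon$. The left-hand side in the corollary dominates \eqref{eq:strong}. The quantity \eqref{eq:strong} and the norms $\|\A u\|_{\lebe^1(H^+)}$ and $\|\BB u\|_{\Tk(H)}$ are invariant under \eqref{eq:scaling}, while $\|u_\varepsilon\|_{\sobo^{k-1,p}}=O(\varepsilon^s)$. Letting $\varepsilon\to0$ gives the estimates with left-hand side \eqref{eq:strong}. These imply (b), because $\lebe^{q,1}\hookrightarrow\lebe^q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domain}]
Near $x\in\partial\Omega$ we flatten the boundary by a chart that sends $x$ to $0$ and whose differential at $x$ is a rotation. The frozen principal parts at $0$ are then those at $x$, up to this rotation.

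(a)$\Rightarrow$(c). Corollary~\ref{cor:local}, with $Z=E_{k-1}$ at boundary points, applies in a neighbourhood of every point of $\overline\Omega$. Take a finite partition of unity $(\varphi_l)$ subordinate to these neighbourhoods, and apply the corollary to each $\varphi_lu$. The commutator $[\A,\varphi_l]$ has order at most $k-1$. The commutator $[\BB_j,\varphi_l]$ has order at most $j-1$, so it maps $\sobo^{k-1,p}(\Omega)$ into $\besov^{k-j-1/p}_{p,p}(\partial\Omega)\hookrightarrow\besov^{k-1-j}_{1,1}(\partial\Omega)$. The norm of $\besov^{k-1+s}_{p,1}(\Omega)$ is equivalent to $\|u\|_{\sobo^{k-1,p}(\Omega)}+\|D^{k-1}u\|_{\besov^s_{p,1}(\Omega)}$. Summing over $l$, we obtain
$$
\|u\|_{\besov^{k-1+s}_{p,1}(\Omega)}\lesssim\|\A u\|_{\lebe^1(\Omega)}+\|\BB u\|_{\Tk(\partial\Omega)}+\|u\|_{\sobo^{k-1,p}(\Omega)} .
$$
The space on the left embeds compactly into $\sobo^{k-1,p}(\Omega)$. By Ehrling's lemma, the last term may be replaced by $\|u\|_{\lebe^1(\Omega)}$. Peetre's embedding gives the Lorentz bound.

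(c)$\Rightarrow$(b)$\Rightarrow$(d) is clear.

(b)$\Rightarrow$(a). Let $u\in\hold_c^\infty(\R^n,V)$, and test \eqref{eq:domain} with \eqref{eq:scaling} in the chart at $x\in\partial\Omega$. We have $\A u_\varepsilon=\varepsilon^{-n}f_\varepsilon(\cdot/\varepsilon)$ and $\BB_ju_\varepsilon=\varepsilon^{k-n-j}g_{j,\varepsilon}(\cdot/\varepsilon)$, where $f_\varepsilon\to\A^xu$ and $g_{j,\varepsilon}\to\BB_j^xu$ in $\hold_c^\infty$. The $\lebe^1$-norms of $u_\varepsilon$ and of $\BB_ju_\varepsilon$, $j\le k-2$, tend to zero. In the limit we get \eqref{eq:main} for $(\A^x,\BB^x)$, and Theorem~\ref{thm:main} applies. At $x\in\Omega$ the same argument gives \eqref{eq:VS} for $\A^x$.

(d)$\Rightarrow$(b) for normal $\BB$. Let $u\in\hold^\infty(\overline\Omega,V)$ and $g=\BB u$. It suffices to find $\tilde u\in\hold^\infty(\overline\Omega,V)$ with $\BB\tilde u=g$ and $\|\tilde u\|_{\sobo^{k,1}(\Omega)}\lesssim\|g\|_{\Tk(\partial\Omega)}$. Indeed, we may then apply (d) to $u-\tilde u$ and the Sobolev inequality to $\tilde u$.

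Let $t$ be the distance to $\partial\Omega$. In terms of $\gamma=\tr_k\tilde u$, we have $\BB_j\tilde u=\BB_j^x(\nu(x))\gamma_j+\sum_{i<j}C_{ji}\gamma_i$ with tangential operators $C_{ji}$ of order at most $j-i$. The matrices $\BB_j^x(\nu(x))$ have smooth right inverses. We can thus solve $\BB\tilde u=g$ recursively for a smooth $\gamma$ with $\|\gamma\|_{\Tk(\partial\Omega)}\lesssim\|g\|_{\Tk(\partial\Omega)}$. After a partition of unity on $\partial\Omega$, extend $\gamma$ in each collar chart by a cut-off of
$$
\ell_\varepsilon\gamma_{k-1}+\sum_{j=0}^{k-2}\sum_{l\ge0}\theta(2^lt)\frac{t^j}{j!}\Delta_l\gamma_j(x').
$$
This map is smooth and has trace $\gamma$. By Bernstein's inequality, the term $(j,l)$ has $\sobo^{k,1}$-norm at most $c\,2^{l(k-1-j)}\|\Delta_l\gamma_j\|_1$. For small $\varepsilon$ we obtain the required $\tilde u$.
\end{proof}

\section{Boundary cancellation and examples}\label{sec:ex}

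Condition \eqref{BC} is void when $E_{k-1}=\{0\}$. For boundary operators of order at most $k-2$, the classical conditions together with cancellation of $\A$ are therefore necessary and sufficient.

\begin{example}[No boundary condition]\label{ex:none}
Let $E=\{0\}$ and let $\A$ be elliptic. Then \eqref{LS} says that $\mathcal N(\xi)=\{0\}$ for all $\xi\ne0$. This space is finite dimensional and invariant under $\partial_t$. It is thus nontrivial exactly if it contains a map $e^{\imag\tau t}v$ with $\operatorname{Im}\tau>0$, $v\ne0$ and $\A(\xi,\tau)v=0$. By homogeneity, \eqref{LS} is boundary ellipticity. Elliptic and boundary elliptic operators are canceling \cite[Prop.~5.1]{GRVS}, so the equivalence of (a) and (b) in Theorem~\ref{thm:main} reduces to \cite[Thm.~1.1]{GRVS}.
\end{example}

\begin{example}[Independence of the conditions]\label{ex:lap}
The operator $\A=\nabla\Delta$ on scalar functions is elliptic and canceling, with $k=3$ and $\mathcal N(\xi)=\Cx e^{-|\xi|t}$. In particular it is not boundary elliptic. For $j=0,1,2$, the single boundary operator $\BB_j=\partial_t^j$ satisfies \eqref{LS}, and $\mathcal I=E_j=\Cx$. By Theorem~\ref{thm:hom}, the inequality
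\begin{equation}\label{eq:example}
\|D^2u\|_{\lebe^{\frac n{n-1}}(H^+)}\le c\|\nabla\Delta u\|_{\lebe^1(H^+)}
\end{equation}
holds under the condition $u|_H=0$ and under the condition $\partial_tu|_H=0$, but fails under the condition $\partial_t^2u|_H=0$. For the tangential Laplacian $\BB_2=\Delta'$ we have $\mathcal I=E_2$ and $\BB_2(\nu)=0$. In this case \eqref{eq:hom} holds and \eqref{eq:main} fails, so the conditions in Theorems~\ref{thm:main} and~\ref{thm:hom} are different.
\end{example}

\begin{example}[Hodge systems]
For $2\le\ell\le n-2$, the operator $\A=(d,d^*)$ on $\ell$-forms is elliptic and canceling \cite{VS}. Its null solutions are harmonic, so the elements of $\mathcal N(\xi)$ have the form $e^{-|\xi|t}(a+dt\wedge b)$ with tangential forms $a$ and $b$. The equations read
$$
\xi\wedge a=0,\qquad|\xi|a=-\imag\,\xi\wedge b,\qquad\iota_\xi b=0,\qquad|\xi|b=\imag\,\iota_\xi a .
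$$
Each of $a$ and $b$ determines the other, so prescribing the tangential part or the normal part satisfies \eqref{LS}. On $\R^{n-1}$, a form of degree $\ell\le n-2$ annihilated by every $\xi\wedge{}$ vanishes, and so does a form of degree $\ell-1\ge1$ annihilated by every $\iota_\xi$. Hence \eqref{BC} holds in both cases. On every bounded smooth domain, Theorem~\ref{thm:domain} gives
$$
\|u\|_{\lebe^{\frac n{n-1},1}(\Omega)}\le c\bigl(\|du\|_{\lebe^1(\Omega)}+\|d^*u\|_{\lebe^1(\Omega)}+\|\nu\wedge u\|_{\lebe^1(\partial\Omega)}+\|u\|_{\lebe^1(\Omega)}\bigr),
$$
and likewise with $\iota_\nu u$ in place of $\nu\wedge u$. For boundary estimates for these systems on the Lebesgue scale, see \cite{BrVS}.
\end{example}

\begin{example}[Varying rank]
The standing assumption in Theorem~\ref{thm:hom} cannot simply be dropped. Let $n\ge3$, $\A=\nabla\Delta$ and $\BB=\BB_1=\partial_1$. Then \eqref{LS} fails where $\xi_1=0$. Yet $\BB u=0$ forces $u|_H=0$ for compactly supported $u$, so \eqref{eq:example} holds. We do not characterize \eqref{eq:hom} for boundary operators that have varying rank and also violate \eqref{LS}. Theorem~\ref{thm:main} and the equivalence of (a)--(c) in Theorem~\ref{thm:domain} carry no such restriction.
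\end{example}

\end{document}
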